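\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RG}{R\Gamma}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fc}{\mathrm{fc}}
\newcommand{\epf}{\mathrm{epf}}

\begin{document}

\title{Tight closure, flat covers and the multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

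\begin{abstract}
We show that tight closure is induced by the Grothendieck topology generated by faithfully flat maps and by finite coverings with closed subschemes. The number of closed subschemes needed is bounded by the multiplicity. For finite covers this holds in every characteristic: a formally unmixed local ring of multiplicity $e$ has a faithfully flat extension which is the union of $e$ closed subschemes, on each of which the given cover has a section. We obtain a direct summand theorem for singular rings: every proper surjective cover is descendable of index at most $e$. We also get $(I^*)^e=I(I^*)^{e-1}$ for every ideal $I$, and the same for the plus closure and the extended plus closure. The bounds are sharp. In mixed characteristic the proof uses Witt vectors and a dimension count, and it does not assume the regular case.
\end{abstract}

\maketitle

\section*{Introduction}

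The \emph{direct summand theorem} says that a regular ring $R$ splits off from each of its finite covers $R\to T$, so that $IT\cap R=I$ for every ideal $I$. Hochster conjectured it and proved it for rings containing a field, and Andr\'e \cite{andre} proved it in general. Over a singular ring the ideals $IT\cap R$ may be larger than $I$, and their union is the \emph{plus closure} $I^+$. In positive characteristic it lies inside the \emph{tight closure} $I^*$ of Hochster and Huneke \cite{HH90}. In mixed characteristic Heitmann's \emph{extended plus closure} $I^{\epf}$ \cite{heitmann} takes over this role.

Brenner \cite{brenner} proposed to study such operations by means of \emph{Grothendieck topologies}: an element belongs to the closure of $I$ if it belongs to $I$ on some cover. He gave natural topologies for the radical, the integral closure, the Frobenius closure and the plus closure, and he left open the search for a natural \emph{tight topology}. The finite topology is not the answer, since $I^+\neq I^*$ in general \cite{BM}.

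\medskip
Our first result is that two familiar kinds of covers generate a tight topology. These are the faithfully flat homomorphisms and the \emph{closed covers}
$$C\longrightarrow C/J_1\times\dots\times C/J_n,\qquad J_1\cdots J_n=0 .$$
If $R$ is of finite type over an excellent local ring of characteristic $p$, then the closure operation which they induce is tight closure (Theorem \ref{tight}). So tight closure is the smallest operation which can be checked after faithfully flat extensions and on closed covers. This description mentions neither the Frobenius nor local cohomology. If we admit only covers of finite presentation, then we get the plus closure (Proposition \ref{plus}). Thus the two closures differ in the same way as the fpqc and the fppf topology.

Our second result bounds the number of closed subschemes, and it holds in every characteristic. Let $R$ be a noetherian ring whose local rings at maximal ideals are formally unmixed of multiplicity at most $e$. Every excellent domain has this property for some $e$. Then for each finite cover $R\to T$ there are a faithfully flat $R$-algebra $C$ and ideals $J_1,\dots,J_e\subseteq C$ such that
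$$J_1\cdots J_e=0\quad\text{and}\quad T\text{ maps to every }C/J_j$$
(Theorem \ref{finite}). In characteristic $p$ one such system computes all tight closures. The case $e=1$ is that of regular rings, where the statement amounts to the existence of \emph{big Cohen--Macaulay algebras} \cite{andre}, \cite{AF}.

This has two consequences in which no big algebras occur. The first is a direct summand theorem for singular rings. Let $Y\to\Spec R$ be proper and surjective, and let $K_Y\to R$ be the fibre of $R\to\RG(Y,\cO_Y)$. Then
$$K_Y^{\otimes e}\longrightarrow R\quad\text{is zero in the derived category,}$$
that is, $Y$ is \emph{descendable of index at most $e$} (Theorem \ref{index}). For $e=1$ this is the derived direct summand theorem of Bhatt \cite{bhatt}. The second consequence is a bound on \emph{reduction numbers} which does not depend on the ideal:
$$(I^*)^e=I\,(I^*)^{e-1},$$
and likewise for $I^+$ and $I^{\epf}$ (Theorem \ref{reduction}). In particular every element of $I^*$ satisfies an equation of integral dependence of degree $e$ over $I$. The statement that regular rings have only tightly closed ideals is the case $e=1$. The number $e$ cannot be lowered, in any positive dimension or any characteristic (Example \ref{sharp}).

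\medskip
We describe the closest earlier work. Hochster \cite[Theorem 11.1]{solid} showed that over a complete local domain tight closure is contraction from big Cohen--Macaulay algebras, and Dietz \cite{dietz} showed that these may be taken to be absolutely integrally closed domains. Our description in characteristic $p$ grows out of these facts. Bhatt and Scholze \cite[Theorem 11.26]{BS17} proved that $h$-covers of noetherian schemes are descendable, with an index depending on the cover. Diembeck \cite{diembeck} identified the invariant $\mu_{\rm bds}$ of \cite{DLMV} with the supremum of the indices of proper birational morphisms. He proved that it is finite for quasi-excellent schemes and for local rings, and that it equals the multiplicity for reduced plane curve singularities. Theorem \ref{index} gives the multiplicity as an upper bound in all dimensions and for all proper covers. Uniform bounds on reduction numbers for ideals with a principal reduction can be found in \cite{GP}.

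If $R$ is a complete local domain containing a field, then we write it as an extension of degree $e$ of a power series ring $A$ and take $C=R\otimes_AP$ for a big Cohen--Macaulay algebra $P$. The $e$ closed subschemes are the $e$ conjugates of $R$. This is a multilinear form of the Cayley--Hamilton argument of Vasconcelos \cite{vasconcelos}. In mixed characteristic a regular subring of degree $e$ need not exist. There we write $R$ as a finite extension of a hypersurface $W(k)[[X_1,\dots,X_d]]/(h)$ and pass to Witt vectors of a perfect ring, where $h$ splits into linear factors. Each factor contributes its own set of conjugates.

Several steps in this construction are adapted from other authors. The factorization of $h$ is due to Fargues and Fontaine \cite{FF} in the case of a valuation ring. The adjunction of roots is a form of Andr\'e's \emph{flatness lemma} (\cite{andre}, \cite[Theorem 7.14]{BS22}). We obtain both from one dimension count, and no perfectoid theory is needed. The localization of an infinite product in Proposition \ref{solve}(iv) is Gabber's \cite{gabber}. The use of Rees algebras in Lemma \ref{rees} follows \cite{MS}; compare also \cite{schwede}.

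\medskip
The paper is organized as follows. Part 1 introduces the topology (\ref{sstop}) and the decompositions (\ref{ssdec}), and it collects what we need about multiplicities (\ref{ssmult}). In Part 2 we construct a perfect ring over whose Witt vectors all the necessary equations can be solved. Part 3 decomposes a local ring, first in positive residue characteristic (\ref{ssp}) and then in characteristic zero (\ref{sszero}). Part 4 deals with tight closure and with reduction numbers, and Part 5 with proper covers. These last two parts are independent of each other.

Outside characteristic $p$ we do not determine the closure operation induced by our topology, and we do not claim that it is trivial on regular rings.

\section{Flat covers and closed covers}

Rings are commutative. For $R$-modules $N\subseteq M$, an element $s\in M$ and an $R$-algebra $T$ we write $s\in NT$ if $s\otimes1$ lies in the image of $N\otimes_RT\to M\otimes_RT$. If $M/N$ is finitely presented, this says that a finite system of linear equations has a solution in $T$. A \emph{finite cover} is a finite homomorphism which is surjective on spectra. The absolute integral closure of a domain $D$ is denoted by $D^+$. A regular sequence is required to generate a proper ideal.

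An algebra over a noetherian local ring is \emph{big Cohen--Macaulay} if some system of parameters is a regular sequence on it, and it is \emph{balanced} if all of them are. The completion of a big Cohen--Macaulay algebra is balanced \cite[Corollary 8.5.3]{BH}. Over a regular local ring a balanced one is faithfully flat \cite[6.7]{HH92}.

\subsection{The $\fc$-topology}\label{sstop}

\begin{definition}
A \emph{closed cover} of a ring $T$ is a homomorphism $T\to\prod_{j=1}^nT/J_j$ with $J_1\cdots J_n=0$; repetitions among the $J_j$ are allowed. An \emph{$\fc$-cover} is a finite composition of faithfully flat homomorphisms and closed covers.
\end{definition}

The $\fc$-covers are stable under composition and base change, so they define a Grothendieck topology on affine schemes. As in \cite{brenner}, it induces the closure operation
$$N^{\fc}=\{s\in M:\ s\in NT\text{ for some $\fc$-cover }R\to T\}.$$

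\begin{lemma}\label{solidlemma}
Let $(D,\fm)$ be a noetherian local ring of dimension $d$, and let $T$ be a $D$-algebra with $H^d_\fm(T)\neq0$. Then $H^d_\fm(T')\neq0$ for every $\fc$-cover $T\to T'$.
\end{lemma}

\begin{proof}
Set $H=H^d_\fm(T)$. By right exactness $H^d_\fm(T')=H\otimes_TT'$. This settles the faithfully flat case. For a closed cover, $H=J_jH$ for all $j$ would give $H=J_1\cdots J_nH=0$.
\end{proof}

\subsection{Decompositions}\label{ssdec}

\begin{definition}
An \emph{$e$-decomposition} of a ring $R$ consists of a faithfully flat $R$-algebra $C$ and ideals $J_1,\dots,J_e\subseteq C$ with $J_1\cdots J_e=0$. The $R$-algebras $C/J_j$ are its \emph{pieces}.
\end{definition}

By repeating an ideal we can increase $e$.

\begin{lemma}\label{nilpotence}
Let $R$ be a noetherian ring with an $e$-decomposition. Then the following hold.
\begin{enumerate}
\item If $I_1,\dots,I_e$ are ideals of $R$ and $f_j\in R$ belongs to $I_j\cdot(C/J_j)$ for all $j$, then
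$$f_1\cdots f_e\in\sum_{j=1}^eI_j\prod_{i\neq j}\bigl(I_i+(f_i)\bigr).$$
\item Let $K$ be a bounded above complex with finitely generated cohomology, and let $\kappa:K\to R$ be a morphism in the derived category. If $K\to R\to C/J_j$ is zero for all $j$, then the derived tensor power $\kappa^{\otimes e}:K^{\otimes e}\to R$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Choose $u_j\in I_jC$ with $f_j-u_j\in J_j$. Then $\prod_j(f_j-u_j)=0$. Expanding the product gives the containment in $C$, and it descends by faithful flatness.

(ii). The morphism $K\to C$ factors through every $J_j$. Hence $K^{\otimes e}\to C$ factors through the multiplication $J_1\otimes^L_R\dots\otimes^L_RJ_e\to C$. This is a morphism from a complex in degrees $\leq0$ to a module, and it is zero on $H^0$. So it is zero. Finally $\Hom(K^{\otimes e},C)=\Hom(K^{\otimes e},R)\otimes_RC$, because $C$ is flat and $K^{\otimes e}$ is represented by a bounded above complex of finite free modules. We conclude by faithful flatness.
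\end{proof}

\begin{lemma}\label{glue}
Let $R$ be noetherian. Suppose that for every maximal ideal $\fm$ we have an $e$-decomposition $(C_\fm;J_{\fm,1},\dots,J_{\fm,e})$ of a faithfully flat extension of $R_\fm$. Then $C=\prod_\fm C_\fm$ and $J_j=\prod_\fm J_{\fm,j}$ form an $e$-decomposition of $R$, with pieces $\prod_\fm C_\fm/J_{\fm,j}$.
\end{lemma}

\begin{proof}
Products of flat modules over a noetherian ring are flat, and $\fm C\neq C$ since $\fm C_\fm\neq C_\fm$. The rest is clear.
\end{proof}

\subsection{Multiplicities and conjugates}\label{ssmult}

A noetherian local ring is \emph{unmixed} if all its associated primes have the same dimension. We write $e(x;R)$ for the multiplicity of a system of parameters $x$. If the residue field is infinite, then the maximal ideal has a reduction $x$, and $e(x;R)$ is the multiplicity of $R$.

\begin{definition}
A noetherian ring $R$ is \emph{of type $(M_e)$} if for every maximal ideal $\fm$ the completion $\hat R_\fm$ is unmixed of multiplicity at most $e$.
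\end{definition}

\begin{lemma}\label{prepare}
\begin{enumerate}
\item An excellent domain is of type $(M_e)$ for some $e$.
\item A complete unmixed local ring $R$ has a flat local extension $R'$ which is complete, unmixed, of the same multiplicity, and has an algebraically closed residue field.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The completions are reduced and equidimensional. For a prime $\fp$ there is a dense open subset of $V(\fp)$ on which $R/\fp$ is regular and $\operatorname{gr}_\fp R$ is flat over $R/\fp$. By normal flatness \cite{bennett} the multiplicity is constant on this subset. Noetherian induction gives a bound.

(ii). Write $R=\Lambda/\fa$ with $\Lambda$ complete and regular. By \cite[$0_{\rm III}$.10.3.1]{EGA} there is a flat local extension $\Lambda'$ which is complete, has an algebraically closed residue field and satisfies $\fm_\Lambda\Lambda'=\fm_{\Lambda'}$. Then $R'=\Lambda'/\fa\Lambda'$ has the same Hilbert function as $R$. Being unmixed, $R$ embeds into a free module over a complete intersection $\Lambda/(f)$ of the same dimension. Hence $R'$ embeds into a free module over $\Lambda'/(f)$, and it is unmixed.
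\end{proof}

\begin{lemma}\label{assemble}
Let $R$ be an unmixed local ring with a system of parameters $x$, and let $C$ be a faithfully flat $R$-algebra. Suppose that for every minimal prime $\fp$ we are given $e(x;R/\fp)$ ideals of $C/\fp C$ with product zero. Then their preimages in $C$, each repeated $\ell(R_\fp)$ times, form an $e(x;R)$-decomposition.
\end{lemma}

\begin{proof}
The ideal $\prod_\fp\fp^{\ell(R_\fp)}$ vanishes at all associated primes, so it is zero. Moreover $e(x;R)=\sum_\fp\ell(R_\fp)\,e(x;R/\fp)$.
\end{proof}

Let $D_0\subseteq D$ be a finite extension of domains of degree $r$. We say that a domain $S\supseteq D_0$ \emph{contains the conjugates} of $D$ if every $D_0$-embedding of $D$ into an algebraic closure $L$ of the quotient field of $S$ has its image in $S$. We list these embeddings as $\sigma_1,\dots,\sigma_r$, repeating each as often as the inseparable degree indicates.

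\begin{lemma}\label{conjugates}
In this situation let $P$ be an $S$-algebra, and let $J_l$ be the kernel of $D\otimes_{D_0}P\to P$, $a\otimes b\mapsto\sigma_l(a)b$. Then $J_1\cdots J_r$ is a torsion module over $D_0$.
\end{lemma}

\begin{proof}
The ideal $J_l$ is generated by the elements $a\otimes1-1\otimes\sigma_l(a)$, so we may assume that $P=S$. Let $E_0\subseteq E$ be the quotient fields of $D_0\subseteq D$. Modulo its $D_0$-torsion, $D\otimes_{D_0}S$ embeds into $E\otimes_{E_0}L$. This is a product of artinian local rings, one for each embedding, and the length of each is the inseparable degree. So the product of the kernels vanishes there.
\end{proof}

\section{Equations over Witt vectors}

In this part $k$ is an algebraically closed field of characteristic $p$ and $X=X_1,\dots,X_d$ are variables. We set $A=W(k)[[X]]$. The coordinates of a Witt vector $w$ are written $w_0,w_1,\dots$, and $[\,\cdot\,]$ is the Teichm\"uller map.

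\subsection{Bases}

\begin{definition}
A \emph{base} is a perfect $k[X]$-algebra $B$ which is $(X)$-adically complete and separated, and on which $X$ is a regular sequence.
\end{definition}

\begin{lemma}\label{base}
\begin{enumerate}
\item If $X$ is a regular sequence on a perfect $k[X]$-algebra $B$, then the $(X)$-adic completion of $B$ is a base. In particular bases exist, and the completed colimit of a chain of bases is a base.
\item If $B$ is a base, then $W(B)$ is $(p,[X])$-adically complete. Via $X_i\mapsto[X_i]$ it is a faithfully flat $A$-algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The Frobenius induces bijections $B/(X_1^t,\dots,X_d^t)\to B/(X_1^{pt},\dots,X_d^{pt})$, so the completion is perfect. The sequence stays regular by \cite[Theorem 8.5.1]{BH}. For the existence complete $k[X^{1/p^\infty}]$.

(ii). The exact sequences $0\to B\to W_{n+1}(B)\to W_n(B)\to0$ show that $[X_1]^t,\dots,[X_d]^t$ is regular on every $W_n(B)$. So they stay exact modulo this sequence. Passing to the limit over $t$, we see by induction that $W_n(B)$ is $([X])$-adically complete. Hence $W(B)=\varprojlim W_n(B)$ is $(p,[X])$-adically complete, and it is an $A$-algebra. The parameters $p,X$ are regular on it. Being complete, it is balanced and therefore faithfully flat.
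\end{proof}

\begin{definition}
Let $B$ be a base. An element $w\in W(B)$ has \emph{order $m$} if $w_0,\dots,w_{m-1}$ lie in the radical of $XB$ and $w_m$ is a unit.
\end{definition}

The ideal $XB$ lies in the Jacobson radical. So $w$ has order $m$ if and only if its image in $W(L)$ has valuation $m$ for every homomorphism $B\to L$ to an algebraically closed field which kills $X$. The order is preserved by homomorphisms of bases. An element of order one has the form $\xi=[\xi_0]+pu$ with a unit $u$, and it lies in the Jacobson radical of $W(B)$.

\begin{lemma}\label{teich}
Let $B$ be a base, let $\xi\in W(B)$ have order one, and let $\gamma\in B$. If $[\gamma]\in\xi W(B)$, then $\gamma=0$.
\end{lemma}

\begin{proof}
Write $[\gamma]=\xi s$ and $s=[s_0]+ps'$. Then $\gamma=\xi_0s_0$. Subtracting $[\xi_0][s_0]$ and dividing by $p$ gives $us=-[\xi_0]s'$. Suppose that $s=[\xi_0^n]w$, and write $w=[w_0]+pw'$. Then $s'=[\xi_0^n]w'$, so $s$ is divisible by $[\xi_0^{n+1}]$. By induction $s_0\in\bigcap_n\xi_0^nB=0$.
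\end{proof}

\subsection{Solving equations}

Let $B$ be a perfect ring. Consider one polynomial equation $G=0$ over $W(B)$ in finitely many unknowns, each of which is either a Witt vector or a Teichm\"uller element. The first $n$ coordinates of $G$ are polynomials over $B$ in a finite number $\nu_n$ of unknown coordinates. Each Witt vector contributes $n$ to $\nu_n$, and each Teichm\"uller element contributes $1$.

\begin{lemma}\label{count}
Suppose that for all $n\geq1$ and all homomorphisms $B\to L$ to algebraically closed fields, the solutions of $G=0$ in $W_n(L)$ form a non-empty set of dimension at most $\nu_n-n$. Then there is a solution over a perfect faithfully flat $B$-algebra $B'$, such that every solution over a perfect $B$-algebra is induced from it.
\end{lemma}

\begin{proof}
Let $B_n$ be the polynomial ring over $B$ in the $\nu_n$ coordinates, modulo the first $n$ coordinates of $G$. By assumption it is a relative global complete intersection with non-empty fibres. So it is faithfully flat over $B$ \cite[Tag 00SW]{stacks}. The same then holds for $\varinjlim B_n$ and, as $B$ is perfect, for the perfection $B'$ of this ring.
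\end{proof}

\begin{proposition}\label{solve}
Let $B$ be a base. Each of the following problems has a solution after passing to a suitable base over $B$.
\begin{enumerate}
\item Given $h\in W(B)$ of order $m\geq2$, write $h=\xi\eta$ with $\xi$ of order one and $\eta$ of order $m-1$.
\item Given $\xi$ of order one and a monic polynomial $F$ of positive degree over $W(B)$, find a root of $F$ modulo $\xi$.
\item Given $\xi$ of order one and $a\in W(B)$, find $\alpha$ with $a\equiv[\alpha]$ modulo $\xi$.
\item Let $\gamma\in B$, and let $\Theta$ be a matrix and $v$ a vector over $W(B)$. Suppose that $\Theta t=[\gamma^{1/p^n}]v$ is solvable for every $n$. Achieve that $\gamma=0$ or that $\Theta t=v$ is solvable.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i)--(iii) we check the hypothesis of Lemma \ref{count}, and at the end we complete by Lemma \ref{base}(i). Recall that $W_n(L)=W(L)/p^n$ with $W(L)$ a discrete valuation ring.

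(i). Consider $\xi\eta=h$ with unknowns $\xi,\eta$, so that $\nu_n=2n$. There is the solution $(1,h)$. The elements $\xi\in W_n(L)$ of valuation $i<n$ form a set of dimension $n-i$. For each of them the possible $\eta$ form the empty set or a coset of $p^{n-i}W_n(L)$, which has dimension $i$. The solutions with $\xi=0$ have dimension at most $n$. So Lemma \ref{count} applies and gives $B'$.

Set $B''=B'[1/(\xi_1\eta_{m-1})]$, which is perfect and flat over $B$. Choose $B\to L$ killing $X$. Then $h$ has valuation $m$ in $W(L)$, and the solution $(p,h/p)$ defines a homomorphism $B''\to L$. Hence $XB''\neq B''$, and the completion of $B''$ is a base. At any of its points which kill $X$, the valuations of $\xi$ and $\eta$ are at most $1$ and $m-1$, and their sum is $m$. So the orders are as required.

(ii). Consider $F(t)=\xi s$ with unknowns $t,s$, so that $\nu_n=2n$. If $\xi_0\neq0$ in $L$, then $t$ is arbitrary and determines $s$. If $\xi_0=0$ in $L$, then $\xi$ is $p$ times a unit. The only condition on $t$ is then that $t_0$ is a root of $F$ modulo $p$, and $s$ is determined up to $p^{n-1}W_n(L)$. In both cases the solution set is non-empty of dimension $n$.

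(iii). Consider $[\alpha]=a+\xi s$ with unknowns $[\alpha],s$, so that $\nu_n=n+1$. If $\xi_0\neq0$ in $L$, then $\alpha$ is arbitrary and determines $s$. Otherwise $\alpha=a_0$, and $s$ is determined up to $p^{n-1}W_n(L)$. In both cases the dimension is $1$.

(iv). Assume that $\gamma\neq0$. Let $\Pi=\prod_{n\in\mathbb N}B$, with $B$ embedded diagonally, and let $g=(\gamma^{1/p^n})_n\in\Pi$. The ring $\Pi$ is perfect and $X$ is regular on it. If $g^c\in X\Pi$ for some $c$, then $\gamma^c\in(X)^{p^n}B$ for all $n$. This is impossible, since $B$ is separated and reduced. So $X$ is regular on $\Pi[1/g]$, and the completion of this ring is a base. The given solutions combine to a solution of $\Theta t=[g]v$ over $W(\Pi)=\prod_nW(B)$, and $[g]$ has become a unit.
\end{proof}

\subsection{Saturated bases}

\begin{definition}
A base $B$ is \emph{saturated} if all problems of Proposition \ref{solve} over $B$ have a solution over $B$ itself.
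\end{definition}

\begin{proposition}\label{saturate}
Every base maps to a saturated base.
\end{proposition}

\begin{proof}
The hypotheses and the solutions of the problems are preserved by homomorphisms of bases. Given a base $B_\lambda$, we well-order the problems over it and solve them one after another, taking completed colimits at limit steps. This gives a base $B_{\lambda+1}$ in which they are all solved. Repeat this for all countable ordinals $\lambda$, again with completed colimits at limit ordinals, and set $B=\varinjlim_{\lambda<\omega_1}B_\lambda$.

This colimit commutes with countable limits. So $B$ is complete, hence a base, and $W(B)=\varinjlim W(B_\lambda)$. A problem over $B$, together with its hypothesis, is given by countably many elements and countably many equations. It therefore comes from some $B_\lambda$, and it is solved in $B_{\lambda+1}$.
\end{proof}

\begin{proposition}\label{domain}
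Let $B$ be a saturated base. Then every element of $W(B)$ of order $m\geq1$ is a product of $m$ elements of order one. If $\xi$ has order one, then $W(B)/(\xi)$ is an absolutely integrally closed domain.
\end{proposition}

\begin{proof}
The first statement follows by induction from problem (i). If $\gamma\beta=0$ in $B$, then $\gamma^{1/p^n}\beta=0$ for all $n$. Problem (iv) with $\Theta=0$ and $v=[\beta]$ gives $\gamma=0$ or $\beta=0$. So $B$ is a domain.

By problem (iii) any two elements of $W(B)/(\xi)$ are represented by $[\alpha]$ and $[\beta]$. If their product is zero, then $\alpha\beta=0$ by Lemma \ref{teich}, and one of them vanishes. The ring is non-zero, since $\xi$ is not a unit. Monic polynomials split by problem (ii).
\end{proof}

\section{The decomposition of a local ring}

\subsection{Positive residue characteristic}\label{ssp}

Let $R$ be a complete unmixed local ring whose residue field $k$ is algebraically closed of characteristic $p$. We allow $R$ to have equal or mixed characteristic. A system of parameters $x=x_1,\dots,x_d$ defines a finite homomorphism $A=W(k)[[X]]\to R$.

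\begin{theorem}\label{decomposition}
Let $B$ be a saturated base and let $e=e(x;R)$. Then $C=R\otimes_AW(B)$ carries an $e$-decomposition of $R$ with the following properties. Each piece $P$ is, as a $W(B)$-algebra, of the form $W(B)/(\xi)$ with $\xi$ of order one, and:
\begin{enumerate}
\item $P$ is an absolutely integrally closed domain, and the kernel of $R\to P$ is a minimal prime $\fp$.
\item The sequence $x$ is regular on $P$.
\item Let $N\subseteq M$ be finitely generated $R$-modules and $s\in M$. If there is an element $c\in R\setminus\fp$ with $c^{1/p^n}s\in N(R/\fp)^+$ for all $n$, then $s\in NP$.
\end{enumerate}
\end{theorem}

\begin{proof}
The algebra $C$ is faithfully flat by Lemma \ref{base}(ii). By Lemma \ref{assemble} we may assume that $R$ is a domain. The kernel of $A\to R$ is then a prime of height one, generated by an element $h$. Set $R_0=A/(h)$, and let $r$ be the degree of $R_0\subseteq R$. As $X$ is a system of parameters of $R_0$, the element $h$ is congruent modulo $(X)$ to $p^m$ times a unit, for some $m\geq1$. Since $R_0$ is Cohen--Macaulay and has the same residue field as $R$, we get
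$$e=r\cdot e(X;R_0)=r\cdot\ell\bigl(A/(h,X)\bigr)=rm .$$

The image of $h$ in $W(B)$ has order $m$. By Proposition \ref{domain} we have $h=\xi^{(1)}\cdots\xi^{(m)}$ with factors of order one, and each $P_j=W(B)/(\xi^{(j)})$ is an absolutely integrally closed domain.

We claim that $R_0\to P_j$ is injective. Write $\xi=\xi^{(j)}$ and $h=\xi\eta$, and suppose that $a\in A\setminus(h)$ lies in $\xi W(B)$. Then $a\eta\in hW(B)$. By flatness $a$ is a non-zero divisor modulo $h$, so $\eta\in\xi\eta W(B)$. But $\eta$ is a non-zero divisor because $h$ is one. So $\xi$ would be a unit, which is not the case.

Hence $P_j$ contains the conjugates $\sigma_{j1},\dots,\sigma_{jr}$ of $R$ over $R_0$. They define surjections $C\to P_j$, whose kernels we call $J_{jl}$. These are $mr=e$ ideals. We have $C/\xi^{(j)}C=R\otimes_{R_0}P_j$. So by Lemma \ref{conjugates}, for every $y_j\in\prod_lJ_{jl}$ there is a non-zero $\delta_j\in R_0$ with $\delta_jy_j\in\xi^{(j)}C$. Therefore
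$$\delta_1\cdots\delta_m\cdot y_1\cdots y_m\in hC=0 .$$
As $C$ is flat over the domain $R$, we get $y_1\cdots y_m=0$. Thus $\prod_{j,l}J_{jl}=0$. We have constructed the decomposition and proved (i).

(ii). For every $i\leq d$ the sequence $X_1,\dots,X_i,h$ is regular on $A$, hence on $W(B)$. So $\xi$ is a non-zero divisor on $W(B)/(X_1,\dots,X_i)$ for $0\leq i\leq d$. It follows that $X_{i+1}$ is a non-zero divisor on $W(B)/(X_1,\dots,X_i,\xi)$ for $i<d$. Moreover $xP\neq P$, since $\xi$ and $X$ lie in the Jacobson radical.

(iii). By (i) the embedding $R\to P$ extends to $R^+$. The image of $c$ is represented by some $[\gamma]$, and $\gamma\neq0$. In the domain $P$ the class of $[\gamma^{1/p^n}]$ differs from the image of $c^{1/p^n}$ by a root of unity. So $[\gamma^{1/p^n}]s\in NP$ for all $n$. Choose a presentation matrix of $M/N$ and a vector representing $s$, and lift their images in $P$ to $W(B)$. If we append $\xi$ times the identity matrix to the presentation matrix, we obtain a problem of type (iv). As $B$ is saturated and $\gamma\neq0$, we get $s\in NP$.
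\end{proof}

\subsection{Characteristic zero}\label{sszero}

Here we use the theorem of Hochster and Huneke \cite[Theorem 3.9]{HH95}: complete local domains containing a field have balanced big Cohen--Macaulay algebras, and for a local homomorphism $\tilde S\to S$ of such domains they can be chosen together with a compatible homomorphism $\tilde P\to P$.

Let $R$ be a complete unmixed local ring whose residue field $k$ is algebraically closed of characteristic zero. A coefficient field and a system of parameters $x$ define a finite homomorphism $A=k[[X]]\to R$. For every minimal prime $\fp$ the extension $A\subseteq R/\fp$ has degree $e(x;R/\fp)$.

\begin{proposition}\label{zero}
Let $S$ be a domain, finite over $A$, which contains the conjugates of all $R/\fp$. Let $P$ be a balanced big Cohen--Macaulay $S$-algebra. Then $R\otimes_AP$ carries an $e(x;R)$-decomposition. Its pieces are copies of $P$, made into $R$-algebras by the finitely many $A$-homomorphisms $R\to S$.
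\end{proposition}

\begin{proof}
The algebra $P$ is faithfully flat over $A$, so $R\otimes_AP$ is faithfully flat over $R$. In particular $R/\fp\otimes_AP$ has no $A$-torsion. Now apply Lemmas \ref{conjugates} and \ref{assemble}.
\end{proof}

\subsection{Finite covers}

\begin{theorem}\label{finite}
Let $R$ be a ring of type $(M_e)$ and let $R\to T$ be a finite cover. Then $R$ has an $e$-decomposition such that $T$ admits an $R$-algebra homomorphism to every piece.
\end{theorem}

\begin{proof}
By Lemmas \ref{glue} and \ref{prepare}(ii) we may assume that $R$ is complete, local and unmixed, with an algebraically closed residue field. Let $x$ be a minimal reduction of the maximal ideal, so that $e(x;R)\leq e$. For every minimal prime $\fp$ there is an $R$-algebra homomorphism $T\to(R/\fp)^+$. In positive residue characteristic the result follows from Theorem \ref{decomposition}(i). In characteristic zero choose $S$ in Proposition \ref{zero} so large that every $A$-homomorphism $R\to S$ extends to $T$.
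\end{proof}

\section{Tight closure}

\subsection{The closure induced by the $\fc$-topology}

Let $R$ be noetherian of characteristic $p$, and let $N\subseteq M$ be finitely generated modules. Recall that $s\in N^*$ if there is an element $c$ outside the minimal primes with $cs^q\in N^{[q]}$ for all large $q=p^n$. We denote by $N^\circledast$ the set of those $s\in M$ which belong to the tight closure of $N$ after completion at every maximal ideal. It contains $N^*$. If $R$ is of finite type over an excellent local ring, then $N^\circledast=N^*$, because completely stable weak test elements exist \cite[Theorem 6.1]{HH94}.

\begin{theorem}\label{tight}
Let $R$ be a noetherian ring of characteristic $p$. Then the following hold.
\begin{enumerate}
\item If $R$ is of type $(M_e)$, then it has an $e$-decomposition such that for all finitely generated modules $N\subseteq M$
$$N^{\fc}=N^\circledast=\{s\in M:\ s\in NP\text{ for every piece }P\}.$$
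\item If $R$ is excellent, then $N^{\fc}=N^\circledast$ for all finitely generated modules $N\subseteq M$.
\end{enumerate}
In particular, the $\fc$-topology induces tight closure on every ring of finite type over an excellent local ring of characteristic $p$.
\end{theorem}

\begin{proof}
We may assume that $M$ is free. We first show that $N^{\fc}\subseteq N^\circledast$ for any $R$. Let $s\in NT$ for an $\fc$-cover $T$. Let $D$ be the quotient of some $\hat R_\fm$ by a minimal prime, of dimension $d$. Then $H^d_\fm(T\otimes_RD)\neq0$ by Lemma \ref{solidlemma}. By duality there is a non-zero $D$-linear map $\varphi:T\otimes_RD\to D$ \cite[Corollary 2.4]{solid}. After composing it with a multiplication we may assume that $c=\varphi(1)\neq0$.

Write $s=\sum t_in_i$ with $t_i\in T$ and $n_i\in N$. Raising the coordinates to the $q$-th power and applying $\varphi$, we get $cs^q\in N^{[q]}D$ for all $q$. Tight closure can be checked modulo the minimal primes, so $s\in N^\circledast$.

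(i). For every maximal ideal choose $\hat R_\fm\to R'$ as in Lemma \ref{prepare}(ii). Decompose $R'$ by Theorem \ref{decomposition}, using a minimal reduction of its maximal ideal. Let $s\in N^\circledast$, and let $c\in\hat R_\fm$ be a multiplier as in the definition. By flatness $c$ lies in no minimal prime $\fp$ of $R'$. Taking $q$-th roots gives $c^{1/q}s\in N(R'/\fp)^+$ for all large $q$, and hence for all $q$. By Theorem \ref{decomposition}(iii) we have $s\in NP$ for every piece $P$.

This containment passes to products. So it holds for the pieces of the decomposition of $R$ given by Lemma \ref{glue}, which does not depend on $N$ or $s$. The product of these $e$ pieces is an $\fc$-cover of $R$. Together with the first step this gives both equalities.

(ii). The rings $R/\fp$, for the minimal primes $\fp$ taken with suitable repetitions, form a closed cover of $R$. The minimal primes of $\hat R_\fm/\fp\hat R_\fm$ are minimal primes of $\hat R_\fm$. So $s\in N^\circledast$ implies the same containment over $R/\fp$. Now apply (i) to each $R/\fp$, which is possible by Lemma \ref{prepare}(i).
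\end{proof}

Recall that $R\to T$ is \emph{pure} if $M\to M\otimes_RT$ is injective for all $M$. An element $f$ belongs to $(g_1,\dots,g_n)$ if and only if the \emph{forcing algebra} $R[T_1,\dots,T_n]/(f-\sum g_iT_i)$ is pure. For tight closure one has to multiply $e$ copies of the forcing equation.

\begin{corollary}
Let $R$ be a ring of characteristic $p$ and of type $(M_e)$. Then the following are equivalent for $f,g_1,\dots,g_n\in R$.
\begin{enumerate}
\item $f\in(g_1,\dots,g_n)^\circledast$.
\item The $R$-algebra $U=R[T_{ij}]\big/\bigl(\prod_{j=1}^e(f-\sum_{i=1}^ng_iT_{ij})\bigr)$ is pure.
\end{enumerate}
\end{corollary}

\begin{proof}
If (i) holds, then $U$ maps to the faithfully flat algebra $C$ of Theorem \ref{tight}(i), so it is pure. If (ii) holds, then $H^d_\fm(U\otimes_RD)\neq0$ for every $D$ as in the preceding proof. The $e$ factors define a closed cover of $U$ on which $f$ belongs to the ideal. We conclude by Lemma \ref{solidlemma} and the first step of that proof.
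\end{proof}

\subsection{Covers of finite presentation}

\begin{proposition}\label{plus}
Let $R$ be a noetherian domain, let $N\subseteq M$ be finitely generated modules and let $s\in M$. Then the following are equivalent.
\begin{enumerate}
\item $s\in NR^+$.
\item $s\in NT$ for some $T$ obtained from $R$ by finitely many closed covers and faithfully flat homomorphisms of finite presentation.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) $\Rightarrow$ (ii). Let $s\in NS$ for a finite extension domain $S$. Choose a finite free extension $R'$ over which monic equations for generators of $S$ split. The minimal primes $\fq$ of $R'$ give a closed cover. Each $R'/\fq$ contains the conjugates of $S$.

(ii) $\Rightarrow$ (i). Let $V$ be the localization of $R^+$ at a maximal ideal. It is a local, absolutely integrally closed domain. So Zariski coverings, finite covers and closed covers of $\Spec V$ have sections. By \cite[Tag 05WN]{stacks} every fppf covering is refined by a composition of Zariski coverings and finite locally free covers, so it also has a section. Hence $T$ maps to $V$, and $s\in NV$. This holds for all $V$, so $s\in NR^+$.
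\end{proof}

\subsection{Reduction numbers}

For an arbitrary noetherian ring, $I^+$ consists of the elements $f$ with $f\in IT$ for some finite cover $T$. For a local domain $R$ of residue characteristic $p$, Heitmann's full extended plus closure $I^{\epf}$ consists of the elements $f$ for which there is $c\neq0$ with $c^{1/n}f\in(I,p^n)R^+$ for all $n\geq1$.

\begin{theorem}\label{reduction}
Let $R$ be a ring of type $(M_e)$, and let $I\mapsto I^{\rm cl}$ be one of the following operations.
\begin{enumerate}
\item The plus closure, in any characteristic.
\item Tight closure, if $R$ has characteristic $p$.
\item The extended plus closure, if $R$ is a local domain of residue characteristic $p$.
\end{enumerate}
Then for all ideals $I_1,\dots,I_e$ and all $f_j\in I_j^{\rm cl}$ we have
$$f_1\cdots f_e\in\sum_{j=1}^eI_j\prod_{i\neq j}\bigl(I_i+(f_i)\bigr).$$
In particular $(I^{\rm cl})^e=I\,(I^{\rm cl})^{e-1}$ for every ideal $I$.
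\end{theorem}

\begin{proof}
We apply Lemma \ref{nilpotence}(i). In case (i) one finite cover works for all $f_j$, and we use Theorem \ref{finite}. In case (ii) we use Theorem \ref{tight}(i).

In case (iii) we may, by Krull's intersection theorem, replace each $I_j$ by $I_j+\fm^t$ for an arbitrary $t$. Then $I_j$ contains a power of $p$, so there is $c\neq0$ with $c^{1/p^n}f_j\in I_jR^+$ for all $n$ and $j$. Choose $\hat R\to R'$ as in Lemma \ref{prepare}(ii). By flatness $R$ embeds into $R'/\fp$ for every minimal prime $\fp$, so $R^+$ embeds into $(R'/\fp)^+$. By Theorem \ref{decomposition}(iii), $f_j\in I_jP$ for all pieces $P$ of an $e$-decomposition of $R'$. This is also an $e$-decomposition of $R$.
\end{proof}

\section{Proper covers}

For a proper morphism $Y\to\Spec R$ with $R$ noetherian, let $K_Y\to R$ be the fibre of $R\to\RG(Y,\cO_Y)$. Following \cite[Definition 11.18]{BS17}, we call $Y$ \emph{descendable of index at most $n$} if $K_Y^{\otimes n}\to R$ is zero. Index at most one means that $R\to\RG(Y,\cO_Y)$ splits.

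\subsection{Blow-ups}

Let $(S,\fm)$ be a complete local domain of dimension $d$, and let $\fa$ be a non-zero proper ideal. Let $\cR=S[\fa t]$ be its Rees algebra and $\fM=\fm+\cR_+$. The $\fM$-adic completion of $\cR$ is $\tilde S=\prod_n\fa^nt^n$. This is a complete local domain of dimension $d+1$ which surjects onto $S$.

\begin{lemma}\label{rees}
Let $Z$ be the blow-up of $\fa$, and let $P$ be an $S$-algebra which is derived $\fm$-complete. Suppose that $\tilde S\to S\to P$ factors through a big Cohen--Macaulay $\tilde S$-algebra $\tilde P$. Then $K_Z\to S\to P$ is zero.
\end{lemma}

\begin{proof}
We have $H^i(K_Z)=0$ for $i\leq0$, and $K_Z$ is generically zero. The fibre of $Z$ over a prime of height $c\geq1$ has dimension at most $c-1$. So $H^i(K_Z)$ is supported in codimension at least $i$. Hence $\RG_\fm(K_Z)$ lies in degrees $\leq d$.

The triangle $\RG_{\cR_+}(\cR)\to\cR\to\bigoplus_n\RG(Z,\cO(n))$ identifies $K_Z$ with the part of degree zero of $\RG_{\cR_+}(\cR)$. Therefore $\RG_\fm(K_Z)\to K_Z\to P$ factors as
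$$\RG_\fm(K_Z)\longrightarrow\RG_\fM(\cR)\longrightarrow\RG_\fM(\tilde P)\longrightarrow\tilde P\longrightarrow P .$$
The complex $\RG_\fM(\tilde P)$ is concentrated in degree $d+1$, so this composition is zero. Since $P$ is derived complete, $\Hom(K_Z,P)=\Hom(\RG_\fm(K_Z),P)$.
\end{proof}

In characteristic zero the theorem of Hochster and Huneke provides such algebras. In positive residue characteristic we must adapt a given piece, and the decomposition theorem itself allows us to do so.

\begin{lemma}\label{functorial}
Let $B$ be a saturated base, let $\xi$ have order one, and let $S\subseteq W(B)/(\xi)$ be a finite $A$-algebra in which the images $x_i$ of the $X_i$ form a system of parameters. Let $\tilde S\to S$ be a surjection from a complete local domain of dimension $d+1$. Then there is a saturated base $B'$ over $B$ such that $\tilde S\to S\to W(B')/(\xi)$ factors through a big Cohen--Macaulay $\tilde S$-algebra.
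\end{lemma}

\begin{proof}
Let $\fq$ be the kernel of $\tilde S\to S$, and choose $0\neq\tilde x_0\in\fq$. We choose lifts $\tilde x_i$ of $x_i$ such that $\tilde x_0,\dots,\tilde x_d$ is a system of parameters. This can be done inductively by prime avoidance. Indeed, the minimal primes of $(\tilde x_0,\dots,\tilde x_{i-1})$ have dimension $d-i+1$, whereas $S/(x_1,\dots,x_i)$ has dimension $d-i$. We get a finite homomorphism $\tilde A=A[[X_0]]\to\tilde S$. Its composition with $\tilde S\to S$ is the given map $A\to S$, extended by $X_0\mapsto0$.

Let $\tilde B$ be a saturated base, for the variables $X_0,\dots,X_d$, over the completion of $B[X_0^{1/p^\infty}]$. The sequences $X_0^{1/p^n},X_1,\dots,X_d$ are regular on the perfect ring $\tilde B$. So $X_1,\dots,X_d$ is regular on the perfect ring $\tilde B/(X_0^{1/p^\infty})$. Let $B'$ be a saturated base over its completion, and set $P'=W(B')/(\xi)$.

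The homomorphisms $\tilde S\to S\to P'$ and $W(\tilde B)\to W(B')\to P'$ agree on $\tilde A$. They define a homomorphism $\tilde S\otimes_{\tilde A}W(\tilde B)\to P'$. By Theorem \ref{decomposition} its source carries a decomposition of $\tilde S$ whose pieces are big Cohen--Macaulay algebras. Since $P'$ is a domain, the homomorphism factors through one of them.
\end{proof}

\subsection{The direct summand theorem for singular rings}

\begin{theorem}\label{index}
Let $R$ be a ring of type $(M_e)$. Then every proper surjective morphism $Y\to\Spec R$ is descendable of index at most $e$.
\end{theorem}

\begin{proof}
The formation of $K_Y$ and of $\Hom(K_Y^{\otimes e},R)$ commutes with flat base change. By Lemma \ref{prepare}(ii) we may assume that $R$ is complete, local and unmixed, with an algebraically closed residue field. Let $x$ be a minimal reduction of the maximal ideal. By Lemma \ref{nilpotence}(ii) it suffices to find an $e$-decomposition such that $K_Y\to P$ is zero for every piece $P$.

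Consider a finite homomorphism $R\to S$ to a domain such that $Y$ has a point over the quotient field of $S$. The closure of this point in $Y\times_R\Spec S$ is proper and birational over $S$. It is therefore dominated by the blow-up $Z$ of a non-zero ideal $\fa$ \cite[Tag 081T]{stacks}. Then $K_Y\to R\to S$ factors through $K_Z\to S$. If $\fa=S$, then $K_Z=0$ and there is nothing more to do. So we assume below that $\fa$ is a proper ideal.

Suppose first that the residue characteristic is $p$. Start with the decomposition of Theorem \ref{decomposition}, and let $P=W(B)/(\xi)$ be a piece. It contains $(R/\fp)^+$, so it contains a domain $S$ as above. Choose $B'$ as in Lemma \ref{functorial}. The ring $P'=W(B')/(\xi)$ is derived complete, being the cokernel of a map of complete modules. By Lemma \ref{rees} the morphism $K_Y\to P'$ is zero. Base change along $W(B)\to W(B')$ gives an $e$-decomposition on $R\otimes_AW(B')$ in which $P$ is replaced by $P'$. We treat the other pieces in the same way, one after another. The vanishing already obtained is preserved at each step.

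Suppose now that the residue characteristic is zero. Choose $S$ in Proposition \ref{zero} so large that $Y$ has a point over its quotient field for each $A$-homomorphism $R\to S$. Let $\fa$ be the product of the corresponding ideals. By the theorem of Hochster and Huneke there are compatible balanced big Cohen--Macaulay algebras $\tilde P\to P$ for $\tilde S\to S$, and we may replace $P$ by its completion. Then Lemma \ref{rees} applies to every piece of the decomposition on $R\otimes_AP$.
\end{proof}

\subsection{Examples}

\begin{example}\label{sharp}
Let $\Lambda$ be a complete regular local ring of positive dimension and of any characteristic, and let $x$ be a regular parameter. Set
$$R=\Lambda[z]/(z^e-x^{e+1})\ \subseteq\ T=\Lambda[w]/(w^e-x),\qquad z=xw .$$
Then $R$ is a complete local domain of multiplicity $e$, and $z\in xT$. On the other hand $z^n\notin xR$ for $n<e$. So the exponent in Theorem \ref{reduction} cannot be lowered. By Lemma \ref{nilpotence}(i) the number of pieces in Theorem \ref{finite} cannot be lowered either.

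The index of $Y=\Spec T$ is exactly $e$. Let $E$ be the Koszul complex of $x$. The class of $z$ in $H^0(E)=R/(x)$ dies in $H^0(E\otimes T)$, so it comes from $H^0(E\otimes K_Y)$. Hence the class of $z^n$ in $H^0(E^{\otimes n})=R/(x)$ comes from $H^0(E^{\otimes n}\otimes K_Y^{\otimes n})$. If $K_Y^{\otimes n}\to R$ is zero, then $z^n\in xR$, and so $n\geq e$.
\end{example}

\begin{example}
The bound for tight closure is also attained by normal rings. Let $k$ be a field of characteristic $p$ not dividing $2e(2e+1)$, and let
$$R=k[[x,y,z]]/(z^e+x^{2e}+y^{2e+1}).$$
This is a normal domain of multiplicity $e$. The element $z$ is integral over $(x,y)^2$, so $z\in(x,y)^*$ by the Brian\c con--Skoda theorem for tight closure \cite[Theorem 5.4]{HH90}. But $z^{e-1}\notin(x,y)$. So the reduction number of $(x,y)^*$ with respect to $(x,y)$ is exactly $e-1$.
\end{example}

\end{document}
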